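# Sup-norm estimates for $\bar\partial$ on convex domains hold in $\mathbb C^2$ and fail in $\mathbb C^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every bounded convex domain in $\mathbb C^2$ we solve $\bar\partial u=f$ with $L^p$ estimates for all $1\le p\le\infty$. The constant is an absolute multiple of the diameter, and no regularity or finite type hypothesis is needed. For every $n\ge3$ we construct a smoothly bounded convex domain in $\mathbb C^n$, strongly convex away from one boundary point, on which $L^p$ solvability fails for $4(n-1)/(n-2)\le p\le\infty$. Sup-norm estimates also fail on every irreducible classical Cartan domain of rank at least two.

## 1. Introduction

On which domains does a $\bar\partial$-closed $(0,1)$-form in $L^p$ have a $\bar\partial$-primitive in $L^p$? Zhang [Z] proved weighted estimates on products of planar domains and deduced $L^p$ estimates on the Hartogs triangle for $4\le p<\infty$. Khanh and Nguyen [KN] extended the range to $1<p<\infty$, and Li [L] treated $p=\infty$ on products. These results rely on an exact product structure.

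Pseudoconvexity alone is not enough, by examples of Sibony [S], Berndtsson [B] and Fornæss–Sibony [FS]. Du [D] recently showed that sup-norm estimates can fail even for real-analytic boundaries of finite type.

For convex domains the question has remained open. The sup-norm problem in $\mathbb C^2$ is Problem 6.4.1 in [BFGK] and Problem 3 in [FK]. Problem 6.3.2 in [BFGK] asks for $L^p$ estimates on smooth convex domains in $\mathbb C^n$. The best previous results known to us are these.

* On smooth convex domains of finite type, Hölder estimates, and hence sup-norm estimates, hold (Diederich–Fischer–Fornæss [DFF], Cumenge [C]).
* On smooth convex domains in $\mathbb C^2$, Polking [P] proved $L^p$ estimates for $1<p<\infty$, and Range [R] proved Hölder and BMO estimates.
* Sup-norm estimates hold on special classes of convex domains of infinite type in $\mathbb C^2$, under restrictions on the flatness of the boundary (Fornæss–Lee–Zhang [FLZ], Khanh [K]).

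We settle the sup-norm problem in all dimensions. Derivatives are taken in the sense of distributions, and forms are measured in the Euclidean norm.

**Theorem A.** *There is an absolute constant $C$ with the following property. For every bounded convex domain $\Omega\subset\mathbb C^2$ there is a linear operator $T$, defined on the $\bar\partial$-closed $(0,1)$-forms in $L^1(\Omega)$, such that $\bar\partial Tf=f$ and*
$$\|Tf\|_{L^p(\Omega)}\le C\operatorname{diam}(\Omega)\,\|f\|_{L^p(\Omega)},\qquad 1\le p\le\infty .$$

**Theorem B.** *For every $n\ge3$ there is a bounded convex domain $\Omega\subset\mathbb C^n$ with $C^\infty$ boundary, strongly convex away from one boundary point, such that:*

1. *some $\bar\partial$-closed $(0,1)$-form continuous on $\overline\Omega$ has no bounded $\bar\partial$-primitive;*
2. *for each $p\ge 4(n-1)/(n-2)$, some $\bar\partial$-closed $(0,1)$-form in $L^p(\Omega)$ has no $\bar\partial$-primitive in $L^p(\Omega)$.*

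Henkin–Leiterer and Sergeev raised the problem of uniform estimates on the classical Cartan domains. See Dong–Li–Treuer [DLT], who obtain bounded solutions under stronger assumptions on the data.

**Theorem C.** *On every irreducible classical Cartan domain of rank at least two, in its standard convex realization, some bounded $\bar\partial$-closed $(0,1)$-form has no bounded $\bar\partial$-primitive.*

We do not claim that the exponent in Theorem B is sharp.

**Method.** Theorem A uses the weighted formulas of Berndtsson and Andersson [BA], in Andersson's formalism [A], and a covering by cells akin to McNeal's polydiscs [M]. A cell has a long radius $r$ and a short radius $\delta$, and contributes $O(r)$ to the $L^1$ norm of the kernel. Near a flat part of the boundary, arbitrarily many dyadic values of $\delta$ occur with the same $r$, so these bounds cannot be summed.

We show that in $\mathbb C^2$ such cells form a controlled number of chains. Along each chain the domain is close to a product, and convexity makes the errors summable. We choose the weights so that the $O(r)$ term is bounded by these errors. In $\mathbb C^3$, arbitrarily many flat discs can converge, and a theta series turns this into an obstruction.

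## 2. Cells in a convex domain

Until the end of Section 5, $\Omega\subset\mathbb C^2$ is a bounded convex domain with smooth boundary and diameter $D$. All implied constants in Sections 2–5 are absolute. A *covector* is a complex linear functional, which we also regard as a $(1,0)$-form. We write $\langle\cdot,\cdot\rangle$ for the real inner product and $\operatorname{avg}$ for a mean value.

Let $\mathcal L$ be the set of real affine functions that are positive on $\Omega$. For $\ell\in\mathcal L$, define the covector $\ell'$ by $\ell(y)=\ell(x)+\operatorname{Re}\ell'(y-x)$. For $x\in\Omega$ put
$$m_x(\xi)=\inf\{t>0:x+\xi/t\in\Omega\}=\sup_{\ell\in\mathcal L}\frac{(-\operatorname{Re}\ell'\xi)_+}{\ell(x)},$$
$$\|\xi\|_x=\max_\theta m_x(e^{i\theta}\xi)=\sup_{\ell\in\mathcal L}\frac{|\ell'\xi|}{\ell(x)}.$$
The function $m_x(\xi)$ is sublinear in $\xi$ and convex in $x$.

Let $B(x,t)=\{y:\|y-x\|_x<t\}$, so that $B(x,1)\subset\Omega$. If $\|y-x\|_x\le t<1$, then $|\ell(y)/\ell(x)-1|\le t$ for all $\ell\in\mathcal L$. Hence
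$$(1+t)^{-1}m_x\le m_y\le(1-t)^{-1}m_x,\tag{2.1}$$
and the same holds for the norms.

Let $\delta(x)\le r(x)\le D$ be the best constants in
$$|\xi|/r(x)\le\|\xi\|_x\le|\xi|/\delta(x).$$
Thus $\delta(x)$ is the distance to $\partial\Omega$, and $r(x)$ is the largest radius of a complex affine disc in $\Omega$ centered at $x$.

Let $\ell_x\in\mathcal L$ be the distance to the supporting hyperplane at a boundary point nearest to $x$. It is unique for almost every $x$. Put $a_x=\ell_x'$. Then
$$|a_x|=1,\qquad \ell_x\ge\delta\ \text{ on }\Omega,\qquad \ell_x(x)=\delta(x),\qquad |a_x\xi|\le\delta(x)\|\xi\|_x .$$
In particular,
$$\delta(z)\le\delta(x)(1+\|z-x\|_x),\qquad x,z\in\Omega.\tag{2.2}$$

Write $\xi\wedge\xi'=\det(\xi,\xi')$. For every unit covector $a$,
$$|\xi\wedge\xi'|\le|\xi|\,|a\xi'|+|\xi'|\,|a\xi|,\tag{2.3}$$
as one sees in unitary coordinates with $a\xi=\xi_2$.

**Lemma 1.** *If $|v|=1$ and $|a_xv|\le A\delta(x)/r(x)$, then*
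$$|v\wedge\xi|\le(A+1)\delta(x)\|\xi\|_x,\qquad \|v\|_x\le(A+2)/r(x).$$

*Proof.* The first inequality follows from (2.3) and $|\xi|\le r(x)\|\xi\|_x$. Apply it to a unit vector $v^0$ with $\|v^0\|_x=1/r(x)$. The component of $v$ orthogonal to $\mathbb Cv^0$ then has length at most $(A+1)\delta(x)/r(x)$. This gives the second inequality. ∎

Taking $A=0$, we obtain
$$\|\xi\|_x\approx\frac{|\xi|}{r(x)}+\frac{|a_x\xi|}{\delta(x)},\qquad |B(x,t)|\approx t^4r(x)^2\delta(x)^2.\tag{2.4}$$

**The covering.** Fix $\kappa=10^{-5}$. Choose a maximal family of points $x_\alpha\in\Omega$ for which the balls $B(x_\alpha,\kappa/10)$ are disjoint. By (2.1), the balls $B(x_\alpha,\kappa/2)$ cover $\Omega$. The *cells* are the sets $U_\alpha=B(x_\alpha,\kappa)$. We write $r_\alpha,\delta_\alpha,\|\cdot\|_\alpha$ for the quantities at $x_\alpha$.

Write $\beta\sim\alpha$ if $U_\beta$ meets $U_\alpha$. In that case the two norms agree within a factor $2$, and
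$$B(x_\beta,3\kappa)\subset B(x_\alpha,9\kappa).\tag{2.5}$$
By comparison of volumes, each cell meets boundedly many others. We can therefore color the cells with boundedly many colors so that distinct cells of one color are disjoint.

Choose $\psi_\alpha\in C_c^\infty(U_\alpha)$ with values in $[0,1]$, equal to $1$ on $B(x_\alpha,\kappa/2)$, and with $|\partial_\xi\psi_\alpha|\lesssim\|\xi\|_\alpha$. Here $\partial_\xi$ is the real directional derivative. Put $\chi_\alpha=\psi_\alpha/\sum_\beta\psi_\beta$. For each color $\nu$ put
$$\chi_\alpha^\nu=\Big(1-\sum_{\beta\text{ of color }\nu}\psi_\beta\Big)\chi_\alpha+\mathbf 1_{\{\alpha\text{ has color }\nu\}}\psi_\alpha .$$
Each family $(\chi^\nu_\alpha)_\alpha$ is a partition of unity with the same support and derivative bounds. At every point of $\Omega$, some $\chi_\alpha^\nu$ equals $1$.

We next select a representative normal in each cell.

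**Lemma 2.** *There is $y_\alpha\in U_\alpha$ such that the covector $n_\alpha=a_{y_\alpha}$ satisfies*
$$|n_\alpha\xi|\le3\operatorname{avg}_{y\in U_\alpha}|a_y\xi|\qquad\text{for all }\xi .$$

*Proof.* Denote the average by $N(\xi)$, and let $v$ minimize $N$ on the unit sphere. Choose $y_\alpha$ with $|a_{y_\alpha}v|\le N(v)$. For a unit vector $\xi$, averaging (2.3) gives $|v\wedge\xi|\le2N(\xi)$. Hence $|n_\alpha\xi|\le|n_\alpha v|+|v\wedge\xi|\le3N(\xi)$. ∎

Put $L_\alpha=\ker n_\alpha$, and let $t_\alpha$ be the orthogonal projection onto the complex line $x_\alpha+L_\alpha$. By (2.1) and (2.4),
$$\|\xi\|_\alpha^2\approx H_\alpha(\xi):=\frac{|\xi|^2}{r_\alpha^2}+\frac{|n_\alpha\xi|^2}{\delta_\alpha^2}.\tag{2.6}$$
For $\zeta\in U_\alpha$ we also have
$$|\zeta-t_\alpha\zeta|=|n_\alpha(\zeta-x_\alpha)|\le2\kappa\delta_\alpha,\qquad t_\alpha\zeta\in B(x_\alpha,3\kappa).\tag{2.7}$$

## 3. The weights

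Let $E$ consist of the four standard real basis vectors of $\mathbb C^2$ and their negatives. For $e\in E$ put
$$k_e(\xi)=|\xi|^{-2}+\langle\xi,e\rangle|\xi|^{-3},\qquad\text{so that}\qquad 0\le k_e(\xi)\le2|\xi|^{-2}.$$

Consider the planar convex domain $S_\alpha=\Omega\cap(x_\alpha+L_\alpha)$. For $y\in\partial S_\alpha$, let $\ell^y\in\mathcal L$ vanish at $y$, normalized so that the restriction of $(\ell^y)'$ to $L_\alpha$ has norm one. For $\zeta\in U_\alpha$ define the covectors
$$Q_{\alpha,0}(\zeta)=-\frac{n_\alpha}{\delta_\alpha},\qquad Q_{\alpha,e}(\zeta)=-\int_{\partial S_\alpha}k_e(y-t_\alpha\zeta)\,(\ell^y)'\,|dy|\quad(e\in E).$$

**Lemma 3.** *Let $\zeta\in U_\alpha$, and let $j$ range over $\{0\}\cup E$.*

(a) *$\operatorname{Re}Q_{\alpha,j}(\zeta)(z-\zeta)\le13$ for all $z\in\Omega$.*

(b) *$\max_j|Q_{\alpha,j}(\zeta)\xi|\approx\|\xi\|_\alpha$.*

(c) *$|d_\zeta(Q_{\alpha,j}(\zeta)\xi)|\lesssim\|\xi\|_\alpha/r_\alpha$.*

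(d) *If $v,w\in L_\alpha$, $|v|=1$ and $e\in E$, then*
$$\operatorname{Re}Q_{\alpha,e}(\zeta)w=-\int_0^{2\pi}(\partial_wk_e)(e^{i\theta}v)\;m_{t_\alpha\zeta}(e^{i\theta}v)\,d\theta .$$

*Proof.* For $j=0$, the left side of (a) is at most $\ell_{y_\alpha}(\zeta)/\delta_\alpha\le2$, and the upper bounds in (b) and (c) are clear.

Put $t=t_\alpha\zeta$ and parametrize $\partial S_\alpha$ by $y=t+e^{i\theta}v/m_t(e^{i\theta}v)$. The number $\ell^y(t)$ is the distance from $t$ to the tangent line of $S_\alpha$ at $y$. Therefore
$$\ell^y(t)\,|y-t|^{-2}\,|dy|=d\theta .$$
We have $-\operatorname{Re}(\ell^y)'(z-t)\le\ell^y(t)$ and $|(\ell^y)'\xi|\le\ell^y(t)\|\xi\|_t$. It follows that
$$\operatorname{Re}Q_{\alpha,e}(\zeta)(z-t)\le4\pi,\qquad |Q_{\alpha,e}(\zeta)\xi|\le4\pi\|\xi\|_t .$$
With (2.7), these prove (a) and the upper bound in (b). Differentiating $k_e$ costs a factor $|y-t|^{-1}\le\|v\|_t\lesssim1/r_\alpha$, which proves (c).

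Let $\Pi$ be the orthogonal projection onto $L_\alpha$. Since $\sum_ek_e(\xi)e=2\xi|\xi|^{-3}$,
$$\sum_e\operatorname{Re}Q_{\alpha,e}(\zeta)\Pi e=2\int_0^{2\pi}m_t(e^{i\theta}v)\,d\theta\ge4\|v\|_t\gtrsim\frac1{r_\alpha}.$$
So some $|Q_{\alpha,e}(\zeta)v|$ is $\gtrsim1/r_\alpha$. Write $\xi=cv+\xi^\perp$ with $\xi^\perp\perp L_\alpha$. Then $|\xi^\perp|/\delta_\alpha=|Q_{\alpha,0}\xi|$ and $|c|/r_\alpha\lesssim|Q_{\alpha,e}\xi|+|\xi^\perp|/\delta_\alpha$. This proves the lower bound in (b).

Finally, $-\operatorname{Re}(\ell^y)'w$ is the outer normal component of $w$. By the divergence theorem,
$$\operatorname{Re}Q_{\alpha,e}(\zeta)w=-\int_{(x_\alpha+L_\alpha)\setminus S_\alpha}(\partial_wk_e)(y-t)\,dA(y).$$
The integrand is homogeneous of degree $-3$ in $y-t$, so polar coordinates give (d). ∎

Let $\mathcal Q$ be the family of smooth $(1,0)$-forms
$$Q=\frac1{26}\sum_\alpha\chi^\nu_\alpha Q_{\alpha,j},$$
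indexed by the colors $\nu$ and by $j\in\{0\}\cup E$. It has boundedly many members. Put $\eta=\zeta-z$ and $\Phi_Q=1+Q(\zeta)\eta$. Lemma 3(a),(b), and the fact that some $\chi^\nu_\alpha(\zeta)$ equals $1$, give
$$\operatorname{Re}\Phi_Q\ge\frac12,\qquad \prod_{Q\in\mathcal Q}|\Phi_Q|\gtrsim1+\|\eta\|_\zeta\qquad(z,\zeta\in\Omega).\tag{3.1}$$

## 4. The integral formula

Fix $z\in\Omega$. All forms and derivatives below are in the variable $\zeta$. Define
$$g=\bigwedge_{Q\in\mathcal Q}(\Phi_Q-\bar\partial Q)^{-20}=g_0+g_1+g_2,$$
where the powers are expanded in finite Taylor series and $g_k$ has bidegree $(k,k)$. Thus
$$g_0=\prod_Q\Phi_Q^{-20},\qquad g_1=20\,g_0\sum_Q\frac{\bar\partial Q}{\Phi_Q}.$$
The form $g$ is holomorphic in $z$.

Call $\alpha$ *transversal* if $|n_\alpha(\zeta-z)|\ge\delta_\alpha/6$ for all $\zeta\in U_\alpha$. Put
$$s_\alpha=\begin{cases}n_\alpha/(n_\alpha\eta)&\text{if $\alpha$ is transversal},\\ \partial\log H_\alpha(\eta)&\text{otherwise},\end{cases}\qquad s=\sum_\alpha\chi_\alpha s_\alpha .$$
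Our kernel is
$$K_z=s\wedge g_1+g_0\,s\wedge\bar\partial s .$$
It is jointly measurable in $(z,\zeta)$ and smooth in $\zeta\ne z$.

On $U_\alpha$, take unitary coordinates whose first axis is $L_\alpha$, and divide them by $r_\alpha$ and $\delta_\alpha$ respectively. In these coordinates the forms $Q$ and the functions $\chi_\beta$ have bounded $C^1$ norms. The coefficients of $s$ are $O(1+\|\eta\|_\alpha^{-1})$, and those of $\bar\partial s$ are $O(1+\|\eta\|_\alpha^{-2})$. Returning to Euclidean norms and using (3.1), we find that on $U_\alpha$
$$|K_z|\lesssim\frac{r_\alpha}{|U_\alpha|}\,\frac{1+\|\eta\|_\alpha^{-3}}{(1+\|\eta\|_\alpha)^{20}},\qquad |g_2|\lesssim\frac1{|U_\alpha|\,(1+\|\eta\|_\alpha)^{20}}.\tag{4.1}$$
By (2.2), both forms tend to zero as $\zeta\to\partial\Omega$, locally uniformly in $z$. Integrating (4.1) in $z$ gives
$$\sup_\zeta\int_\Omega|K_z(\zeta)|\,dV(z)\lesssim D.\tag{4.2}$$

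**Lemma 4.** *For $u\in C^1(\overline\Omega)$, the function $Pu(z)=-\frac1{4\pi^2}\int_\Omega u\,g_2$ is holomorphic in $\Omega$, and*
$$u(z)-Pu(z)=\frac1{4\pi^2}\int_\Omega\bar\partial u\wedge K_z .$$

*Proof.* Holomorphy follows from that of $g_2$, together with (4.1) and (2.2).

Let $\iota$ be contraction with $\sum\eta_k\,\partial/\partial\zeta_k$. Then $\nabla=\iota-\bar\partial$ is an antiderivation with $\nabla^2=0$. Since $\Phi_Q-\bar\partial Q=1+\nabla Q$, we have $\nabla g=0$.

Away from $z$ we have $\iota s=1$, so $\iota\bar\partial s=0$. There $\iota$ is injective on $(2,2)$-forms, so $(\bar\partial s)^2=0$. Hence $\nabla(s+s\wedge\bar\partial s)=1$, and
$$\nabla\big((s+s\wedge\bar\partial s)\wedge g\big)=g.$$
The $(2,2)$ part of this identity is $dK_z=\bar\partial K_z=-g_2$.

Apply Stokes' theorem to $uK_z$ outside a small ball about $z$. There is no contribution from $\partial\Omega$. By the Cauchy–Fantappiè formula, the integral of $s\wedge\bar\partial s$ over the small sphere is $(2\pi i)^2$. Also $g_0=1$ at $\zeta=z$, $s=O(|\eta|^{-1})$ and $\bar\partial s=O(|\eta|^{-2})$. Shrinking the ball proves the formula. ∎

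## 5. The sup-norm estimate

**Proposition 5.** $\displaystyle\sup_z\int_\Omega|K_z(\zeta)|\,dV(\zeta)\lesssim D$.

*Proof.* Fix $z$. Put $\lambda_\alpha=1+\|x_\alpha-z\|_\alpha$ and $I_\alpha=\int_{U_\alpha}|K_z|\,dV$. By (4.1),
$$I_\alpha\lesssim r_\alpha\lambda_\alpha^{-20}.\tag{5.1}$$

**Step 1: sorting the cells into chains.** Fix powers of two $\lambda\ge1$ and $r\le D$. Consider the indices with
$$\lambda\le\lambda_\alpha<2\lambda,\qquad 2r\le r_\alpha<4r .$$
There are finitely many of them, by (2.2), and they satisfy $|x_\alpha-z|\le8\lambda r$. Divide them into $O(\lambda^4\cdot\lambda^3)$ *classes*, within each of which
$$|x_\alpha-x_{\alpha'}|\le\frac r{100},\qquad |a_{x_\alpha}-a_{x_{\alpha'}}|\le\frac1{100\lambda}.$$

Fix a class, and let $\delta_*$ be the least $\delta_\alpha$ in it. By a translation and a unitary map, place the corresponding center at $0$ and arrange that $\ell_0(\zeta)=\delta_*+\operatorname{Re}\zeta_2$. Then
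$$|z_1|\le8\lambda r,\qquad|z_2|\le2\lambda\delta_* .$$
Put $\mathbf h=(1,0)$. By Lemma 1, $\Omega$ contains the disc $\{(t,0):|t|<r\}$. Every $\ell_y$ is positive on this disc and majorizes $\delta$, so
$$r|a_y\mathbf h|\le\ell_y(0),\qquad\delta_*\le\ell_y(0)\qquad(y\in\Omega).\tag{5.2}$$

Let $x=x_\alpha$ belong to the class, and write $a_x\xi=a_1\xi_1+a_2\xi_2$. We have $|a_x(x-z)|\le2\lambda\delta_\alpha$ and $|a_2|\ge1/2$. Hence
$$|x_2|\le6\lambda\delta_\alpha+16\lambda r|a_1| .$$
Also $-\operatorname{Re}x_2\le\delta_*\le\delta_\alpha$. Thus (5.2) gives
$$r|a_1|\le\ell_x(0)=\delta_\alpha-\operatorname{Re}(a_1x_1+a_2x_2)\le2\delta_\alpha+\frac{r|a_1|}{100}+\frac{|x_2|}{100\lambda}.$$
Together these inequalities yield
$$r|a_1|\le3\delta_\alpha,\qquad |x_2|\le54\lambda\delta_\alpha .$$
Lemma 1, with $v=\mathbf h$ and $A=12$, now shows that
$$\frac1{13}\max\Big(\frac{|\xi_1|}r,\frac{|\xi_2|}{\delta_\alpha}\Big)\le\|\xi\|_\alpha\le8\max\Big(\frac{|\xi_1|}r,\frac{|\xi_2|}{\delta_\alpha}\Big).\tag{5.3}$$

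Divide the class into $O(\lambda^2)$ *chains*, such that for each chain there is $\omega\in\mathbb C$ with $|\omega|\le54\lambda$ and $|x_{\alpha,2}-\delta_\alpha\omega|\le\delta_\alpha/100$ for all its members. We shall prove that
$$\sum_{\alpha\text{ in a chain}}I_\alpha\lesssim r\lambda^{-14}.\tag{5.4}$$
There are $O(\lambda^9)$ chains for each pair $(\lambda,r)$. Summing (5.4) over the chains, and then over dyadic $\lambda\ge1$ and $r\le D$, will prove the proposition.

From now on $\alpha$ ranges over one chain. Put $b=1/50$ and
$$R_\alpha=\{|\zeta_1|<br,\ |\zeta_2-\delta_\alpha\omega|<b\delta_\alpha\}.$$
Let $2R_\alpha$ be the concentric bidisc with doubled radii. By (5.3),
$$B(x_\alpha,9\kappa)\subset R_\alpha\subset2R_\alpha\subset B(x_\alpha,1/2).\tag{5.5}$$

If $\delta_\alpha\in[\sigma,2\sigma]$, the cell $U_\alpha$ has volume $\approx r^2\sigma^2$ and lies in $\{|\zeta_1|<r,\ |\zeta_2|\lesssim\lambda\sigma\}$. So there are $O(\lambda^2)$ such cells. Since $\delta\approx\delta_\alpha$ on $R_\alpha$, the sets $R_\alpha$ have overlap $O(\lambda^2)$. The same is true of the intervals $[\delta_\alpha/2,\delta_\alpha]$. Moreover, with $\rho=\max_\alpha\delta_\alpha\le4r$,
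$$\sum_\alpha\delta_\alpha\lesssim\lambda^2\rho.\tag{5.6}$$

**Step 2: the tilts of the normals are summable.** Put
$$\varepsilon_\alpha=\delta_\alpha^{-1}\operatorname{avg}_{y\in R_\alpha}\ell_y(0).$$
We claim that
$$\sum_\alpha\varepsilon_\alpha\lesssim\lambda^5.\tag{5.7}$$

Fix $t$ with $|t|<r/2$ and an angle $\phi$. On the interval of $\sigma\ge0$ for which $y=(t,\sigma e^{i\phi})$ lies in $\Omega$, put $d(\sigma)=\delta(y)$. The function $d$ is $1$-Lipschitz, and $0<d(\sigma)\le\ell_0(y)\le\delta_*+\sigma$. Since $\ell_y$ touches $\delta$ from above at $y$, for almost every $\sigma$ we have
$$0<\ell_y(t,0)=d-\sigma d'=-\sigma^2(d/\sigma)' .$$
This is at most $3\delta_*$ when $\sigma\le\delta_*$. Its integral against $\sigma^{-2}d\sigma$ over $\sigma>\delta_*$ is at most $2$. Therefore
$$\int\frac{\ell_y(t,0)}{(\delta_*+\sigma)^3}\,\sigma\,d\sigma\le4 .$$
By (5.2), $\ell_y(0)\le2\ell_y(t,0)$. Integrating in $t$ and $\phi$ gives
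$$\int_{\Omega\cap\{|y_1|<r/2\}}\frac{\ell_y(0)}{(\delta_*+|y_2|)^3}\,dV(y)\lesssim r^2 .$$
On $R_\alpha$ we have $\delta_*+|y_2|\lesssim\lambda\delta_\alpha$. So $\varepsilon_\alpha$ is at most $C\lambda^3r^{-2}$ times the part of this integral over $R_\alpha$. The overlap bound proves (5.7).

**Step 3: the changes in the horizontal slices are summable.** For $|t|<br$ and $\theta\in[0,2\pi]$ put
$$F(w)=F_{t,\theta}(w)=r\,m_{(t,w)}(e^{i\theta}\mathbf h),\qquad o_\alpha(t,\theta)=\sup_{|\xi|<b}\big|F(\delta_\alpha(\omega+\xi))-F(\delta_\alpha\omega)\big| .$$
We claim that
$$\sum_\alpha o_\alpha(t,\theta)\lesssim\lambda^2.\tag{5.8}$$

The function $F$ is convex and nonnegative. It is at most $2$ at $w=0$. By (2.1), (5.3) and (5.5), it is at most $14$ on each disc $|w-\delta_\alpha\omega|<2b\delta_\alpha$. Thus $\sigma\mapsto F(\sigma\omega)$ has total variation at most $28$ on $[0,\rho]$. Let $V_\alpha$ be its variation on $[\delta_\alpha/2,\delta_\alpha]$.

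For $|\xi|<b$ and $c=\delta_\alpha/(2\rho)$ we have
$$\delta_\alpha(\omega+\xi)=(1-c)\,\sigma\omega+c\,\rho(\omega+2\xi),\qquad \sigma=\frac{\delta_\alpha}{2(1-c)}\in[\delta_\alpha/2,\delta_\alpha].$$
By convexity,
$$F(\delta_\alpha(\omega+\xi))-F(\delta_\alpha\omega)\le V_\alpha+7\delta_\alpha/\rho .$$
The same bound for $-\xi$, together with midpoint convexity, gives the matching lower bound. Hence $o_\alpha\le V_\alpha+7\delta_\alpha/\rho$. The overlap bound and (5.6) prove (5.8).

**Step 4: these errors control the kernel.** Put
$$\mathcal E_\alpha(t)=\varepsilon_\alpha+\frac{\delta_\alpha}r+\int_0^{2\pi}o_\alpha(t,\theta)\,d\theta .$$
In view of (5.6)–(5.8), inequality (5.4) follows from
$$I_\alpha\lesssim r\lambda^{-19}\operatorname{avg}_{|t|<br}\mathcal E_\alpha(t).\tag{5.9}$$

Fix $\alpha$ and abbreviate $\varepsilon=\varepsilon_\alpha$ and $\delta=\delta_\alpha$. Let $c_0$ be a small absolute constant. If $\lambda\varepsilon\ge c_0$, then (5.9) follows from (5.1). So assume $\lambda\varepsilon<c_0$.

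Let $\beta\sim\alpha$; the index $\beta$ need not belong to the chain. By (2.5), (2.7) and (5.5), both $U_\beta$ and $t_\beta(U_\beta)$ lie in $R_\alpha$. Also $|U_\beta|\approx|R_\alpha|$. Lemma 2 and (5.2) give
$$|n_\beta\mathbf h|\lesssim\varepsilon\delta/r.\tag{5.10}$$

We first show that $\beta$ is transversal. Choose $y\in R_\alpha$ with $\ell_y(0)\le\varepsilon\delta$. By (5.5) and (5.2),
$$\delta/2\le\ell_y(y)\le2\varepsilon\delta+|y_2|,\qquad |z_2|\le2\lambda\delta_*\le2\lambda\varepsilon\delta .$$
Thus throughout $R_\alpha$ we have $|\eta_2|\ge(\frac12-2b-4\lambda\varepsilon)\delta$ and $|\eta_1|\le9\lambda r$. If $c_0$ is small, (5.10) yields $|n_\beta\eta|\ge\delta/3\ge\delta_\beta/6$ on $R_\alpha$, as required.

Consequently $s=\sum_{\beta\sim\alpha}\chi_\beta\, n_\beta/(n_\beta\eta)$ on $U_\alpha$, and $\bar\partial$ acts only on the factors $\chi_\beta$. Writing $s=s^1d\zeta_1+s^2d\zeta_2$, we get
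$$|s^1|+\delta|\bar\partial s^1|\lesssim\varepsilon/r,\qquad |s^2|+\delta|\bar\partial s^2|\lesssim1/\delta .$$
We also have $|\bar\partial Q|\lesssim\delta^{-2}$ and $|g_0|\lesssim\lambda^{-20}$. The coefficient of $d\zeta_1$ in $Q$ is $Q\mathbf h$. Therefore, on $U_\alpha$,
$$|K_z|\lesssim\lambda^{-20}\Big(\frac{\varepsilon}{r\delta^2}+\frac1\delta\sum_{Q\in\mathcal Q}|\bar\partial(Q\mathbf h)|\Big).\tag{5.11}$$

To bound the last term, fix $\zeta\in U_\alpha$ and $j\in\{0\}\cup E$. We claim that there is a number $q$, independent of $\beta$, such that
$$|Q_{\beta,j}(\zeta)\mathbf h-q|\lesssim\mathcal E_\alpha(\zeta_1)/r\qquad\text{whenever }\zeta\in U_\beta.\tag{5.12}$$
For $j=0$ this follows from (5.10), with $q=0$.

Let $j=e\in E$. By (5.10), $L_\beta$ contains a unit vector $v$ with $|v-\mathbf h|\lesssim\varepsilon\delta/r\lesssim\varepsilon$. In particular $\|v-\mathbf h\|_\alpha\lesssim\varepsilon/r$.

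Write $t_\beta\zeta=(t,w)$. Both $(t,w)$ and $(\zeta_1,w)$ lie in $R_\alpha$. By (2.7) and (5.3), their distance in $\|\cdot\|_\alpha$ is at most $32\kappa\delta/r$. Sublinearity and (2.1) give
$$r\,m_{t_\beta\zeta}(e^{i\theta}v)=F_{\zeta_1,\theta}(w)+O\Big(\varepsilon+\frac\delta r\Big)=F_{\zeta_1,\theta}(\delta\omega)+O\Big(\varepsilon+\frac\delta r+o_\alpha(\zeta_1,\theta)\Big).$$
By Lemma 3(b), $|Q_{\beta,e}(\zeta)(v-\mathbf h)|\lesssim\varepsilon/r$. So Lemma 3(d) gives, for $c\in\{1,i\}$,
$$\operatorname{Re}\big(c\,Q_{\beta,e}(\zeta)\mathbf h\big)=-\frac1r\int_0^{2\pi}(\partial_{c\mathbf h}k_e)(e^{i\theta}\mathbf h)\,F_{\zeta_1,\theta}(\delta\omega)\,d\theta+O\Big(\frac{\mathcal E_\alpha(\zeta_1)}r\Big).$$
The integral does not depend on $\beta$. This proves (5.12).

Since $\sum_\beta\bar\partial\chi^\nu_\beta=0$, at the point $\zeta$ we have
$$26\,\bar\partial(Q\mathbf h)=\sum_\beta(Q_{\beta,j}\mathbf h-q)\,\bar\partial\chi^\nu_\beta+\sum_\beta\chi^\nu_\beta\,\bar\partial(Q_{\beta,j}\mathbf h).$$
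The first sum is $O(\mathcal E_\alpha(\zeta_1)/(r\delta))$ by (5.12). The second is $O(r^{-2})$ by Lemma 3(c), and $r^{-2}\le\mathcal E_\alpha/(r\delta)$. Now (5.11) becomes
$$|K_z(\zeta)|\lesssim\frac{\lambda^{-20}\,\mathcal E_\alpha(\zeta_1)}{r\delta^2}.$$
Integration over $U_\alpha\subset R_\alpha$ proves (5.9), and with it the proposition. ∎

**Proof of Theorem A.** For a smoothly bounded convex domain, Lemma 4, (4.2), Proposition 5 and Schur's test give
$$\|u-Pu\|_{L^p}\le CD\,\|\bar\partial u\|_{L^p},\qquad u\in C^1(\overline\Omega),\quad 1\le p\le\infty .$$

Now let $\Omega$ be any bounded convex domain. Exhaust it by smoothly bounded convex domains $\Omega_k\Subset\Omega$, with operators $P_k$. Fix mollifiers $\varphi_k$ with radii tending to zero and smaller than $\operatorname{dist}(\Omega_k,\partial\Omega)$.

A closed form $f\in L^1(\Omega)$ has a primitive $u\in L^1_{\rm loc}(\Omega)$, by the Dolbeault theorem and interior regularity. Put $u_k=u*\varphi_k$ and $T_kf=u_k-P_ku_k$. By Lemma 4, $T_kf$ depends only on $f$, and does so linearly. Moreover,
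$$\|T_kf\|_{L^p(\Omega_k)}\le CD\,\|f\|_{L^p(\Omega)} .$$

The case $p=1$ shows that the holomorphic functions $P_ku_k$ form a locally bounded family. Along a fixed free ultrafilter they converge locally uniformly to a holomorphic function. So $T_kf$ converges in $L^1_{\rm loc}$ along that ultrafilter. Its limit $Tf$ is linear in $f$ and solves $\bar\partial Tf=f$. The estimates pass to the limit by lower semicontinuity. ∎

## 6. The obstruction in dimension at least three

We now reset the notation. Let $m=n-2\ge1$ and
$$q=4+\frac4m=\frac{4(n-1)}{n-2}.$$
Implied constants may depend on $n$. As in Berndtsson's example [B], Fourier coefficients will reduce the problem to one variable.

For $(\tau,z,w)\in\mathbb C\times\mathbb C^m\times\mathbb C$ write $v=\operatorname{Im}\tau$, $y=\operatorname{Im}z$ and $s=\operatorname{Im}w-|y|^2/v$. Our model is the tube over the light cone,
$$\mathcal M=\{v>0,\ s>0\}.$$
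For $k\in\mathbb Z^m$ put
$$E_k=\exp\big(i(w+2k\cdot z+|k|^2\tau)\big),\qquad\text{so that}\qquad |E_k|=\exp\big(-s-|y+kv|^2/v\big).$$
Fix a nonzero smooth function $\phi\ge0$ supported in $|\tau-2i|\le1/2$. For a positive integer $J$ put
$$f_J=\phi(\tau)\sum_{|k|_\infty\le J}E_k\;d\bar\tau .$$
This is a smooth $\bar\partial$-closed form on $\mathbb C^n$. It is *periodic*, by which we mean $2\pi$-periodic in $\operatorname{Re}w$ and in each component of $\operatorname{Re}z$.

For $0<\epsilon<1$ define
$$G_\epsilon=\{\tau:|\operatorname{Re}\tau|<1,\ \epsilon<v<3\},\qquad X=\{\tau\in G_\epsilon,\ |y|_\infty<2Jv,\ 1<s<2\},$$
$$X[L,L']=X\cap\{|\operatorname{Re}z|_\infty<L,\ |\operatorname{Re}w|<L'\}.$$
Let $\mathcal M^\circ$ and $X^\circ$ be period cells of $\mathcal M$ and $X$. Summing and integrating the Gaussians $|E_k|$ gives
$$\sup_{\mathcal M}|f_J|\lesssim1,\qquad\int_{\mathcal M^\circ}|f_J|\,dV\lesssim J^m\approx|X^\circ|.\tag{6.1}$$

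**Lemma 6.** *As $\epsilon\to0$,*
$$\Gamma(\epsilon):=\inf\Big\{\int_{G_\epsilon}\frac{|c|^q}{v}\,dA:\ \frac{\partial c}{\partial\bar\tau}=\phi\text{ on }G_\epsilon\Big\}\longrightarrow\infty .$$

*Proof.* Otherwise weak compactness gives a solution $c$ on $G_0=\bigcup_\epsilon G_\epsilon$ with $\int_{G_0}|c|^q/v<\infty$. Then $\epsilon^{-1}\int_{v<\epsilon}|c|^q\to0$. By Hölder's inequality, $\epsilon^{-1}\int_{v<\epsilon}|c|\to0$.

Testing with cutoffs at height $\epsilon$ now shows that $c$, extended by zero, is holomorphic across the bottom edge of $G_0$. By the identity theorem, $c$ vanishes outside the disc $|\tau-2i|\le1/2$. Hence $\int\phi\,dA=\int\partial c/\partial\bar\tau\,dA=0$, a contradiction. ∎

**Proposition 7.** *For every $A>0$ there are $\epsilon$, $J$ and $L_0\ge2\pi$ with the following property. If $L,L'\ge L_0$ and $\bar\partial u=f_J$ on $X[L,L']$, then*
$$\operatorname{avg}_{X[L,L']}|u|^q\ge A^q .$$

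*Proof.* Take $J\ge\epsilon^{-1/2}$, with $\epsilon$ to be chosen below.

First let $u$ be a periodic solution on all of $X$. It is smooth, and holomorphic in $(z,w)$. For $|k|_\infty\le J$, let $c_k$ be the mean of $u/E_k$ over the periods. It is holomorphic in $(z,w)$ and independent of their real parts. The fibers of $X$ over $\tau$ are connected, so $c_k$ depends only on $\tau$. Averaging the equation gives $\partial c_k/\partial\bar\tau=\phi$.

By Bessel's inequality,
$$\sum_{|k|_\infty\le J}|c_k(\tau)|^2e^{-2s-2|y+kv|^2/v}\le\operatorname{avg}_{\operatorname{Re}z,\operatorname{Re}w}|u|^2 .$$
Average this over $1<s<2$ and over the cube $|y|_\infty<2Jv$, which has volume $(4Jv)^m$. Since $Jv\ge\sqrt v$, each Gaussian has integral $\gtrsim v^{m/2}$ over the cube.

Let $c$ be the arithmetic mean of the $c_k$, and let $X^\circ_\tau$ be the fiber of $X^\circ$ over $\tau$. We obtain
$$v^{-m/2}|c(\tau)|^2\lesssim\operatorname{avg}_{X^\circ_\tau}|u|^2 .$$
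The volume of $X^\circ_\tau$ is proportional to $v^m$, and $m-mq/4=-1$. Also $\partial c/\partial\bar\tau=\phi$. Hölder's inequality and integration in $\tau$ therefore give
$$\operatorname{avg}_{X^\circ}|u|^q\gtrsim\int_{G_\epsilon}|c|^q\,v^{m-mq/4}\,dA\ge\Gamma(\epsilon).$$
By Lemma 6, we can fix $\epsilon$ and $J$ so that every periodic solution satisfies
$$\operatorname{avg}_{X^\circ}|u|^q>2^{m+2}A^q.\tag{6.2}$$

Suppose that no $L_0$ works. Then there are solutions $u_i$ on $X[L_i,L_i']$, with $L_i,L_i'\to\infty$, for which the mean of $|u_i|^q$ is less than $A^q$. Let $\Sigma_i$ be the set of period vectors in the box $|\operatorname{Re}z|_\infty<L_i/2$, $|\operatorname{Re}w|<L'_i/2$. Let $\tilde u_i$ be the average of the translates of $u_i$ by $\Sigma_i$.

On any fixed period cell, and for large $i$, the function $\tilde u_i$ is a solution, and Jensen's inequality bounds the mean of $|\tilde u_i|^q$ by $2^{m+2}A^q$. For a fixed period vector $\sigma$, Hölder's inequality bounds the $L^q$ norm of $\tilde u_i(\cdot+\sigma)-\tilde u_i$ on that cell by a constant independent of $i$ times
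$$\left(\frac{\#(\Sigma_i\,\triangle\,(\Sigma_i+\sigma))}{\#\Sigma_i}\right)^{1-1/q}.$$
This tends to zero. A weak limit of a subsequence is thus a periodic solution that violates (6.2). ∎

## 7. Proofs of Theorems B and C

**Proof of Theorem B.** We place affine copies of pieces of the model in one domain, accumulating at the origin.

*A convex function.* For $j\ge1$ put $r_j=10^{-j-1}$. Apply Proposition 7 with $A_j=jr_j^{-n}$, obtaining $\epsilon_j$ and $J_j$. The intervals $I_j=(r_j,6r_j)$ are disjoint. Put $I_j'=[(2+\epsilon_j)r_j,5r_j]$.

Choose a real function $b_j\in C_c^\infty(I_j)$ equal to $(t/r_j-2)^{-1/2}$ near $I'_j$. Then $6(b_j')^2-2b_jb_j''$ vanishes near $I_j'$. So we can choose $\gamma_j\in C_c^\infty(I_j\setminus I_j')$ with
$$\gamma_j\ge|6(b_j')^2-2b_jb_j''| .$$
Choose $\eta_j\in(0,1)$ decreasing so fast that $b=\sum\eta_jb_j$ and $\gamma=\sum\eta_j^2\gamma_j$ are smooth on $\mathbb R$ and $\int\gamma\le1$. Let $g''=\gamma$, with $g(t)=0$ for $t\le0$. Put
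$$h(t,Y)=g(t)+b(t)^2|Y|^2\ge0,\qquad (t,Y)\in\mathbb R\times\mathbb R^m .$$
The second derivative of $h$ in the direction $(\dot t,\dot Y)$ is
$$2|b\dot Y+2b'\dot t\,Y|^2+\big(\gamma-(6(b')^2-2bb'')|Y|^2\big)\dot t^2 .$$
Thus $h$ is convex where $|Y|\le1$.

*The copies of the model.* Write points of $\mathbb C^n$ as $P=(T,Z,W)$. On $I_j'$ we have $g(t)=\alpha_j+\beta_jt$, with $0\le\beta_j\le1$ and $0\le g(t)\le t$. For a large number $L_j$, define an affine map $\Psi_j(T,Z,W)=(\tau,z,w)$ by
$$\tau=T/r_j-2i,\qquad z=L_j\eta_jZ,\qquad w=L_j^2(W-i\alpha_j-\beta_jT).$$
Whenever $\operatorname{Im}T\in I_j'$,
$$s=L_j^2\big(\operatorname{Im}W-h(\operatorname{Im}T,\operatorname{Im}Z)\big).\tag{7.1}$$

Using the parameters $\epsilon_j$ and $J_j$, put
$$X_j=\Psi_j^{-1}\big(X[L_j\eta_jr_j/n,\ L_j^2r_j]\big).$$
On $X_j$ we have $|T|^2<26r_j^2$, $|\operatorname{Re}Z|<r_j$ and $|\operatorname{Re}W|<2r_j$. As $L_j\to\infty$, we also have $\operatorname{Im}Z=o(1)$ and $0<\operatorname{Im}W\le5r_j+o(1)$ there. Fix $L_j$ so large that Proposition 7 applies and $X_j\subset\{|P|<8r_j\}$.

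*The domain.* Choose $\mu\in C^\infty(\mathbb R)$, zero on $(-\infty,0]$ and with $\mu''>0$ on $(0,\infty)$, such that
$$\mu(64r_j^2)<L_j^{-2}\quad\text{for all }j,\qquad\mu(1)>1 .$$
To obtain it, take any smooth $\mu_0$ with the first two properties and set $\mu(t)=\sum_ic_i\mu_0(t-64r_i^2)$. Choose $c_2,c_3,\dots>0$ sufficiently small and $c_1$ large. Define
$$\varrho(P)=h(\operatorname{Im}T,\operatorname{Im}Z)-\operatorname{Im}W+\mu(|P|^2),\qquad\Omega=\{|P|<1:\varrho(P)<0\}.$$

The function $\varrho$ is smooth and convex on the closed unit ball, and its Hessian is positive definite away from $0$. It is positive on the unit sphere. By (7.1), it is negative on every $X_j$. Hence $\Omega$ is a smoothly bounded convex domain containing all the $X_j$, and it is strongly convex away from the boundary point $0$.

*The data.* Put $F_j=\Psi_j^*f_{J_j}$. By (7.1), $\Psi_j$ maps $\Omega\cap\operatorname{supp}F_j$ into
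$$\mathcal M\cap\{|\operatorname{Re}z|_\infty<L_j\eta_j,\ |\operatorname{Re}w|<2L_j^2\}.$$
The number of period cells meeting this set is at most $Cr_j^{-m-1}|\Psi_j(X_j)|/|X^\circ|$. Since $d\bar\tau=d\bar T/r_j$, (6.1) gives $\|F_j\|_{L^\infty(\Omega)}\lesssim r_j^{-1}$ and $\|F_j\|_{L^1(\Omega)}\lesssim r_j^{-n}|X_j|$. Consequently
$$\|F_j\|_{L^p(\Omega)}\lesssim r_j^{-n}|X_j|^{1/p}.$$

Let $q\le p\le\infty$ and $\bar\partial u=F_j$ on $\Omega$. Proposition 7 and Hölder's inequality give
$$\|u\|_{L^p(\Omega)}\ge A_j|X_j|^{1/p}\gtrsim j\,\|F_j\|_{L^p(\Omega)}.\tag{7.2}$$

Let $\mathcal Z$ be the Banach space of closed $(0,1)$-forms in $L^p(\Omega)$ if $p<\infty$, and in $C(\overline\Omega)$ if $p=\infty$. It contains every $F_j$. Suppose every element of $\mathcal Z$ had a primitive in $L^p$. Apply the open mapping theorem to $\bar\partial$ on $\{u\in L^p:\bar\partial u\in\mathcal Z\}$, with the graph norm. It gives solutions with a uniform bound, contradicting (7.2). ∎

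**Proof of Theorem C.** First let $\mathcal D$ be the domain of symmetric $2\times2$ complex matrices of operator norm less than one. The Cayley transform
$$\mathcal C(Z)=i(I+Z)(I-Z)^{-1}=\begin{pmatrix}\tau&z\\z&w\end{pmatrix}$$
maps $\mathcal D$ biholomorphically onto $\mathcal M$, with $m=1$. Put
$$\Delta(Z)=\det(I-Z)=\frac{-4}{\det(\mathcal C(Z)+iI)} .$$
The function $\tau$ is a polynomial in $Z$ divided by $\Delta$. Hence $|\Delta|^2|d\tau|$ is bounded on $\mathcal D$.

Given $A$, take $\epsilon$ and $J$ from Proposition 7. Let $\Psi_L$ be $\mathcal C$ followed by the automorphism $(\tau,z,w)\mapsto(\tau,Lz,L^2w)$ of $\mathcal M$. By (6.1), the smooth closed form $F=\Delta^2\,\Psi_L^*f_J$ is bounded by an absolute constant.

For large $L$, the image under $\mathcal C$ of $\Psi_L^{-1}(X[L,L^2])$ lies in a fixed bounded set. So $|\Delta|\gtrsim1$ on $\Psi_L^{-1}(X[L,L^2])$. If $\bar\partial u=F$, then Proposition 7, applied to $(u/\Delta^2)\circ\Psi_L^{-1}$, gives $\|u\|_\infty\gtrsim A$. Thus no uniform estimate holds on $\mathcal D$.

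For every irreducible classical domain $\Omega$ of rank at least two, there are linear maps $\iota:\mathcal D\to\Omega$ and $\pi:\Omega\to\mathcal D$ with $\pi\iota=\mathrm{id}$:

* For rectangular or symmetric matrices, embed $Z$ as the upper left $2\times2$ block. Let $\pi$ take the symmetric part of that block.
* For skew-symmetric matrices of size at least four, embed $Z$ as the corner $\left(\begin{smallmatrix}0&Z\\-Z&0\end{smallmatrix}\right)$. Let $\pi$ take the symmetric part of the upper right block of that corner.
* For Lie balls, use the linear isomorphism of $\mathcal D$ with the three-dimensional Lie ball, and project onto the first three coordinates.

The forms $\pi^*F$ are uniformly bounded on $\Omega$. Any solution of $\bar\partial u=\pi^*F$ is smooth, and $u\circ\iota$ solves $\bar\partial(u\circ\iota)=F$ on $\mathcal D$. So no uniform estimate holds on $\Omega$ either. The open mapping theorem completes the proof as before. ∎
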